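\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\e}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title{Chaotic motion of charged particles trapped by a magnetic dipole}
\author{Claude}
\date{Autonomous unpublished manuscript}

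\begin{document}
\maketitle

\begin{abstract}
We study the St\"ormer problem, which describes a charged particle in the field of a magnetic dipole. We prove that the trapped motion is chaotic at every sufficiently small value of the normalized energy, and that its topological entropy stays above a positive constant as this energy tends to zero. By scaling, the spatial problem is chaotic at every energy. The chaos comes from an exponentially small gap between the orbit that leaves the dipole and the orbit that enters it. We obtain an asymptotic formula for this gap and prove, with no numerical input, that its coefficient is not zero. We also find oscillatory motions for uncountably many energies.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The St\"ormer problem. Main statement}

We study a charged particle moving in the field of a magnetic dipole. St\"ormer investigated this system in connection with the polar aurora \cite{Stormer}, and it is the basic model of the radiation belts. Take the mass, the charge and the dipole moment equal to one, and use cylindrical coordinates $(\rho,\varphi,z)$, with $r^2=\rho^2+z^2$. The speed $\mathsf v$ and the momentum $\ell$ conjugate to $\varphi$ are conserved. Trapping occurs for one sign of $\ell$, say $\ell>0$. After multiplying lengths by $\ell$ and time by $\ell^3$, the motion in the meridian plane is governed by
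\begin{equation}\label{eq:H}
H=\frac12\left(p_\rho^2+p_z^2\right)+\frac12\left(\frac1\rho-\frac{\rho}{r^3}\right)^2
\end{equation}
on the level $H=\e^2/2$, where $\e=\mathsf v/\ell^2$.

The potential vanishes on the field line $\rho^2=r^3$, whose two ends lie at the dipole. For $\e<1/4$, the component $\M_\e$ of the energy level over this line has bounded positions. The particle gyrates around the line and bounces between the two hemispheres. The number $\e$ is the ratio of the equatorial gyration radius to the size of the field line, and it is small in the radiation belts.

For small $\e$ the magnetic moment is an adiabatic invariant to all orders, and Braun \cite{Braun70} proved the existence of invariant tori. Whether the motion is really irregular is an old question; see \cite{Dragt,Braun81}. Dragt and Finn \cite{DF} located homoclinic points numerically and concluded that the trapped motion has no further integral. The absence of meromorphic integrals of the complexified system was later proved in \cite{AMY,SK}. Those theorems do not describe the real motion on a given level. We know of no proof of chaos in the adiabatic regime, where the effect is smaller than every power of $\e$. We give one here.

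Let $\Psi$ be the map that sends a crossing of the equator $z=0$ to the next one, where upward and downward crossings are identified by the symmetry $z\mapsto-z$. Let $h(\e)$ be the supremum of the topological entropies of the flow on the compact invariant subsets of $\M_\e$. We call an orbit \emph{oscillatory} if it exists for all $t>0$ and $0=\liminf_{t\to\infty}r(t)<\limsup_{t\to\infty} r(t)$.

\begin{theorem}\label{thm:main}
There is $\e_0>0$ such that the following holds for every $\e\in(0,\e_0)$.
\begin{enumerate}
\item[(1)] The map $\Psi$ has a compact invariant set on which it is semiconjugate to the full shift on $N_\e$ symbols, where $\e\log N_\e\to\sqrt3/4$ as $\e\to0$.
\item[(2)] The flow on $\M_\e$ has a hyperbolic periodic orbit with a transverse homoclinic orbit. Every real analytic first integral on $\M_\e$ is constant.
\end{enumerate}
Moreover,
\begin{equation}\label{eq:entropy}
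\liminf_{\e\to0}h(\e)\ \ge\ \frac{\sqrt3}{8L}=0.156\ldots,\qquad L=\int_0^1\sqrt{1+3s^2}\,ds .
\end{equation}
Finally, every interval $(0,\e_1)$ contains infinitely many $\e$ for which an orbit leaves the dipole and falls back into it, and uncountably many $\e$ for which there is an oscillatory orbit.
\end{theorem}

Since $\e=\mathsf v/\ell^2$ and the unit of time in \eqref{eq:H} is $\ell^{-3}$, we obtain at once the following.

\begin{corollary}
Fix any speed $\mathsf v>0$. For every large enough $\ell$, the spatial problem has a compact invariant set with speed $\mathsf v$, momentum $\ell$ and topological entropy at least $0.15\,\ell^3$. In particular, every positive energy level contains compact invariant sets of arbitrarily large entropy.
\end{corollary}

\begin{remark}
We do not estimate $\e_0$, and we make no claim about $\e_0\le\e<1/4$.
\end{remark}

\subsection{Exponentially small splitting of the orbits through the dipole}

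Our strategy comes from the work of Borondo, Fontich and Mart\'{\i}n \cite{BFM} on the scattering of helium atoms by a copper surface, which builds on Moser's scheme \cite{Moser}. They consider a degenerate periodic orbit at infinity. They continue its invariant manifolds towards their complex singularities and read the splitting from an \emph{inner equation} that contains no parameter. An estimate of the passage near infinity then turns the splitting into chaos. Inner equations were introduced in this subject by Lazutkin; see \cite{Gelfreich,Baldoma}.

In our coordinates the dipole lies at infinity. The place of the invariant manifolds is taken by two single orbits, one leaving the dipole and one entering it. These orbits were studied by St\"ormer and Malmquist, and their relevance to irregular motion is discussed in \cite{DF,Braun81}. Orbits near them gyrate an unbounded number of times before they are reflected. This infinite twist replaces the $\lambda$-lemma of \cite{BFM}.

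The splitting is governed by the complex zeros of the square of the field strength, as in the formal calculations of the jump of the magnetic moment in \cite{Howard,CRF}. In \cite{BFM}, the non-vanishing of the leading coefficient is a hypothesis, supported by numerics and verified for small corrugations. Our inner equation has no parameter that could be taken small. We reduce it to a scalar equation whose formal series has coefficients of controlled sign, and therefore diverges. The link between divergence and a non-zero Stokes constant is well known; see \cite{BGLP} for a recent instance.

\subsection{Structure of the paper}

Section~\ref{sec:coord} introduces the coordinates and states the splitting formula. Section~\ref{sec:chaos} derives Theorem~\ref{thm:main} from this formula and from a description of the passage near the dipole. Sections~\ref{sec:outer} to~\ref{sec:diff} prove the formula. The passage near the dipole is analysed in Appendix~\ref{app}.

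The letters $c,C$ denote positive constants independent of $\e$. We write $f\asymp g$ if $cg\le f\le Cg$, and $o(1)$ refers to $\e\to0$.

\section{Hamiltonian formulation in dipole coordinates and splitting}\label{sec:coord}

\subsection{Dipole coordinates and fast dynamics}

As in \cite{Dragt}, we use the orthogonal coordinates
\[
A=1+a=\frac{\rho^2}{r^3},\qquad \chi=\frac{z}{r^3},
\]
and we call $p$ and $p_\chi$ the momenta conjugate to $a$ and $\chi$. With $s=z/r$ we have $r=(1-s^2)/A$ and
\begin{equation}\label{eq:sigma}
\frac{\chi}{A^2}=\sigma:=\frac{s}{(1-s^2)^2},\qquad \frac{d\sigma}{ds}=\frac{1+3s^2}{(1-s^2)^3}.
\end{equation}
We regard
\[
\beta=(1+3s^2)^{1/2},\qquad b=\beta\,(1-s^2)^{-3},\qquad \rho_0=(1-s^2)^{3/2}
\]
as even functions of $\sigma\in\R$. They satisfy $\rho_0^2b=\beta$. The field strength $B=\beta/r^3$ and the radius $\rho$ are
\[
B=A^3\,b(\chi/A^2),\qquad \rho=A^{-1}\rho_0(\chi/A^2).
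\]
Since $|\nabla\chi|=B$ and $|\nabla A|=\rho B$, Hamiltonian \eqref{eq:H} becomes
\begin{equation}\label{eq:H2}
H=\frac12B^2p_\chi^2+B\mu,\qquad \mu=\frac12\left(mp^2+\frac{a^2}{m}\right),\qquad m=\rho^2B=A\,\beta(\chi/A^2).
\end{equation}
The field line is $a=0$, and its two ends at the dipole are $\chi=\pm\infty$.

\subsection{Poincar\'e--Cartan reduction}

Where $p_\chi>0$ we take $\chi$ as the independent variable. From now on, $\beta$, $b$ and $\rho_0$ are evaluated at $\chi$ unless stated otherwise. Put
\[
X=\frac{a}{\e\rho_0},\qquad Y=\frac{\rho_0b\,p}{\e},\qquad G=\frac Bb,\qquad Q=\frac{\rho}{\rho_0}.
\]
The energy relation gives $p_\chi=\e W/b$, where
\[
W(X,Y,\chi)=G^{-1}\left(1-X^2/Q^2-Q^2G^2Y^2\right)^{1/2}.
\]
The reduced equations $a'=-\partial_pp_\chi$, $p'=\partial_ap_\chi$ take the form
\begin{equation}\label{eq:XY}
X'=-\frac{W_Y}{\e}-\frac{\rho_0'}{\rho_0}X,\qquad
Y'=\frac{W_X}{\e}+\left(\frac{\rho_0'}{\rho_0}+\frac{b'}{b}\right)Y .
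\end{equation}
In the variable $Z=b^{-1/2}(X,Y)=\e^{-1}(a/\sqrt\beta,\sqrt\beta\,p)$ they read
\begin{equation}\label{eq:Z}
Z'=\frac1\e JZ+\frac{\beta'}{2\beta}SZ+F(\chi,Z),\qquad
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad S=\begin{pmatrix}-1&0\\0&1\end{pmatrix},
\end{equation}
with $F=\e^{-1}b^{-1/2}(-\widetilde W_Y,\widetilde W_X)$ and $\widetilde W=W-1+(X^2+Y^2)/2$. Time reversal composed with $z\mapsto-z$ shows that \eqref{eq:Z} is invariant under $(\chi,Z_1,Z_2)\mapsto(-\chi,Z_1,-Z_2)$.

Let $\sigma_0=3\sqrt3/16$ and $d(\chi)=\min_\pm|\chi\mp i\sigma_0|$. For $K\ge0$ we define
\[
\D_K=\left\{\chi\in\C\ \middle|\ \re\chi<\min\left\{\sigma_0/2,\ \big||\im\chi|-\sigma_0\big|-K\e\right\}\right\}.
\]
This is a half-plane from which two sectors opening to the right have been removed. We use the weights
\[
\kappa=\begin{cases}d^{-1},&d\le1,\\ d^{-3/4},&d\ge1,\end{cases}\qquad\qquad \omega=\kappa\,|b|^{-1/2}.
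\]

\begin{lemma}\label{lem:F}
The functions $\beta,b,\rho_0$ extend holomorphically and without zeros to $\D_0$, and
\begin{equation}\label{eq:orders}
\begin{array}{lllll}
d\le1:& |b|\asymp d^{1/4},& |\rho_0|\asymp1,& \beta'/\beta=\OO(d^{-1}),& \omega\asymp d^{-9/8},\\[2pt]
d\ge1:& |b|\asymp d^{3/2},& |\rho_0|\asymp d^{-3/4},& \beta'/\beta=\OO(d^{-3/2}),& \omega\asymp d^{-3/2}.
\end{array}
\end{equation}
If $\chi\in\D_0$, $\e\kappa\le c$ and $|b||Z|^2\le c$, then $F$ is holomorphic and
\begin{equation}\label{eq:Fbounds}
|F(\chi,0)|\le C\omega,\qquad \|\partial_ZF(\chi,Z)\|\le C\left(\e\kappa^2+\e^{-1}|b||Z|^2\right).
\end{equation}
By symmetry, the same holds on $-\D_0$.
\end{lemma}

\begin{proof}
The rational function $\sigma(s)$ has simple critical points at $s=\pm i/\sqrt3$, with values $\pm i\sigma_0$. Its only other finite critical value is $\sigma(\infty)=0$, and the inverse branch with $s(0)=0$ is regular there. Hence this branch extends to the simply connected domain $\D_0$, where it omits $\pm1$, $\pm i/\sqrt3$ and $\infty$.

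The branch maps $[0,i\sigma_0)$ onto $[0,i/\sqrt3)$. So, near $i\sigma_0$, the function $s$ is holomorphic in $(\chi-i\sigma_0)^{1/2}$, and both $\beta$ and $b$ equal $(\chi-i\sigma_0)^{1/4}$ times a non-vanishing holomorphic function of $(\chi-i\sigma_0)^{1/2}$. The point $-i\sigma_0$ is analogous. Near infinity, $1-s^2$ is a holomorphic function of $\chi^{-1/2}$ with a simple zero. This gives \eqref{eq:orders}. It also shows that $\beta,b,\rho_0$ extend to each disc $|\sigma-\chi|\le c\,d(\chi)$, with moduli comparable to those at its centre.

If $|a|\le c\min\{1,d\}$, then $\chi/A^2$ lies in such a disc. Also $|a|/\min\{1,d\}\asymp\e\kappa|X|$. Therefore, for fixed $\chi$, both $G$ and $Q$ are bounded holomorphic functions of $\varpi=\e\kappa X$ on a disc of fixed radius, and they equal $1$ at $\varpi=0$.

Regard $\widetilde W$ as a function of $\zeta=(X,Y)$ and $\varpi$. It is bounded on a fixed polydisc, even in $\zeta$, and $\OO(|\zeta|^4)$ when $\varpi=0$. Thus
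\[
\widetilde W_{\varpi},\ \widetilde W_{\varpi\varpi}=\OO(1),\qquad \widetilde W_{\varpi\zeta}=\OO(|\zeta|),\qquad \widetilde W_{\zeta\zeta}=\OO(|\varpi|+|\zeta|^2).
\]
After substituting $\varpi=\e\kappa X$, the gradient of $\widetilde W$ at $\zeta=0$ is $\OO(\e\kappa)$ and its Hessian is $\OO(\e^2\kappa^2+|\zeta|^2)$. This is \eqref{eq:Fbounds}.
\end{proof}

\subsection{Splitting of the orbits through the dipole}

When $\chi$ and $Z$ are real, we identify $Z$ with $Z_1+iZ_2\in\C$.

\begin{theorem}\label{thm:split}
For small $\e$, equation \eqref{eq:Z} has real solutions $Z^u$ on $(-\infty,0]$ and $Z^s$ on $[0,\infty)$ such that
\[
Z^s(\chi)=\overline{Z^u(-\chi)},\qquad |Z^s(\chi)|\le C\e(1+\chi)^{-3/2}.
\]
The point $P=Z^s(0)$ is a real analytic function of $\e$, and there is a constant $C_*>0$ such that
\begin{equation}\label{eq:split}
\Delta_\e:=|P-\overline P|=(C_*+o(1))\,\e^{-1/8}\exp\left(-\frac{3\sqrt3}{16\,\e}\right).
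\end{equation}
\end{theorem}

The solution $Z^u$ leaves the dipole and $Z^s$ enters it. In the variables of \eqref{eq:H}, formula \eqref{eq:split} says that $Z^u$ first crosses the equator with radial velocity $|\dot\rho|=(C_*/2+o(1))\,\e^{7/8}e^{-\sigma_0/\e}$.

\section{Chaotic dynamics}\label{sec:chaos}

\subsection{The passage near the dipole}

On the equator we use the coordinate $w=(a+ip)/\e$, which is the value of $Z$ at $\chi=0$. The map $\Psi$ is injective, preserves area and orientation, and is analytic in $(w,\e)$. Time reversal gives
\begin{equation}\label{eq:rev}
\Psi\big(\overline{\Psi(w)}\big)=\overline w .
\end{equation}
A \emph{mirror point} of an orbit is a point where $p_\chi=0$.

\begin{theorem}\label{thm:passage}
There is $c_1>0$ such that the following holds for small $\e$, uniformly for $0<\delta:=|w-P|\le\e^9$. The orbit of $w$ has exactly one mirror point before it returns to the equator.
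\begin{enumerate}
\item[(1)] We have $\Psi(w)-\overline P=\varrho\,e^{-i\Theta}(w-P)$, where $\varrho$ and $\Theta$ are real,
\[
\varrho=1+o(1),\qquad \Theta=(c_1+o(1))\,\e^{-1}\delta^{-4/3}.
\]
\item[(2)] The time of flight is $(2L+o(1))/\e$.
\item[(3)] At the mirror point, $B=(1+o(1))\delta^{-2}$, and $a/\sqrt2+i\sqrt2\,p$ is a positive multiple of $e^{-i\Theta_m}(w-P)$, where $\Theta_m=(c_1/2+o(1))\,\e^{-1}\delta^{-4/3}$.
\end{enumerate}
The functions $\Theta$ and $\Theta_m$ are continuous in $(w,\e)$.
\end{theorem}

The proof is in Appendix~\ref{app}.

\subsection{Symbolic dynamics. Proof of Theorem~\ref{thm:main}}

We use the method of stretching along paths \cite{KY,PZ}. Write $\Delta=\Delta_\e$. By \eqref{eq:split}, $0<3\Delta<\e^9$ for small $\e$. Consider the half-plane and the half-annulus
\[
\Pi=\left\{\overline P+te^{i\phi}(P-\overline P)\ \middle|\ t\ge0,\ 0\le\phi\le\pi\right\},\qquad
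\A=\left\{w\in\Pi\ \middle|\ 2\Delta\le|w-P|\le\tfrac52\Delta\right\}.
\]
A \emph{crossing} is a path in $\A$ that joins its two circular sides. By Theorem~\ref{thm:passage}, the function
\[
\phi(w)=\arg\frac{w-P}{P-\overline P}-\Theta(w),\qquad \arg\in[0,\pi],
\]
is a continuous argument of $(\Psi(w)-\overline P)/(P-\overline P)$ on $\A$. Its minimum on the outer side exceeds its maximum on the inner side by a quantity $\asymp\e^{-1}\Delta^{-4/3}$. So there are $N_\e\asymp\e^{-1}\Delta^{-4/3}$ integers $j$ for which $[2\pi j,2\pi j+\pi]$ lies between these two values. For each of them let
\[
\A_j=\{w\in\A\mid 2\pi j\le\phi(w)\le2\pi j+\pi\}.
\]
These sets are compact and pairwise disjoint. By \eqref{eq:split}, $\e\log N_\e\to4\sigma_0/3=\sqrt3/4$.

\begin{lemma}\label{lem:cross}
For each $j$, every crossing has a subpath in $\A_j$ whose image under $\Psi$ is a crossing.
\end{lemma}

\begin{proof}
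Take a subpath in $\A_j$ that joins $\phi=2\pi j$ to $\phi=2\pi j+\pi$. Its image lies in $\Pi$, at distances from $\overline P$ between $(2-o(1))\Delta$ and $(\frac52+o(1))\Delta$. One end of the image is on the ray from $\overline P$ through $P$, so its distance to $P$ is at most $(\frac32+o(1))\Delta$. The other end is on the opposite ray, so its distance to $P$ is at least $(3-o(1))\Delta$. Hence the image contains a crossing.
\end{proof}

Let $\II$ be the compact set of points whose full orbit stays in $\bigcup_j\A_j$. Applying Lemma~\ref{lem:cross} repeatedly to one crossing, we find points with any prescribed finite itinerary. By compactness, every two-sided sequence is the itinerary of a point of $\II$. The itinerary map is continuous because the $\A_j$ are disjoint. This proves (1).

By the variational principle, $\II$ carries ergodic measures with entropy arbitrarily close to $\log N_\e$ or larger. Abramov's formula and Theorem~\ref{thm:passage}(2) then give
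\[
h(\e)\ge\frac{\e\log N_\e}{2L+o(1)} .
\]
The identification by $z\mapsto-z$ has degree two and does not affect the entropy. This proves \eqref{eq:entropy}.

For (2) we use Katok's theorem \cite{Katok}, \cite[Theorem~S.5.9]{KH}: if a $C^2$ diffeomorphism of a compact surface has an ergodic measure of positive entropy, then every neighborhood of its support contains a hyperbolic horseshoe. The restriction of $\Psi$ to a small disc neighborhood of $\A$ extends to a diffeomorphism of the sphere, so the theorem applies. Thus $\Psi$ has a horseshoe, and in particular transverse homoclinic points. An analytic function that is invariant under $\Psi^2$ is then constant near the horseshoe; see \cite[Chapter~III]{Moser}. Since $\M_\e$ is connected, (2) follows.

\subsection{Returning and oscillatory orbits}

It remains to prove the last assertion of Theorem~\ref{thm:main}. Let $w_0=\overline P$ and $w_{k+1}=\Psi(w_k)$ be the successive crossings of the orbit $Z^u$. Let $U=\{|w-\re P|<\Delta_\e\}$. This disc is invariant under conjugation, and Theorem~\ref{thm:passage} applies on $U\setminus\{P\}$. We say that $\e$ is \emph{$n$-returning} if $w_0,\dots,w_{n-2}\in U\setminus\{P\}$ and $w_{n-1}=P$. In this case $Z^u$ falls back into the dipole.

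Suppose that $w_0,\dots,w_{n-1}\in U\setminus\{P\}$ on an interval of values of $\e$. Let $g_n(\e)$ be the value of $p$ at the mirror point that follows $w_{n-1}$. This is an analytic function. We claim that $\e$ is $2n$-returning if and only if $g_n(\e)=0$.

If $g_n(\e)=0$, the velocity in the meridian plane vanishes at the mirror point, and the orbit retraces its path. So $w_{2n-1-j}=\overline{w_j}$ for $0\le j<n$. Here $\overline{w_j}\ne P$ for $j\geq1$, by Theorem~\ref{thm:passage}(1), and $w_{2n-1}=P$. Conversely, if $w_{2n-1}=P$, then \eqref{eq:rev} gives $w_n=\overline{w_{n-1}}$. The arc from $w_{n-1}$ to $w_n$ is then its own time reversal, so $p=0$ at its only mirror point. This proves the claim.

By Theorem~\ref{thm:passage}(3), $g_n$ vanishes exactly when $\arg(w_{n-1}-P)-\Theta_m\in\pi\Z$. For $n=1$, the number $w_0-P$ is purely imaginary and non-zero, so its argument is constant, while $\Theta_m\to\infty$ as $\e\to0$. Hence $g_1$ has infinitely many zeros accumulating at $0$, and they are isolated. They are $2$-returning values.

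Now let $\e_*$ be an isolated $n$-returning value. Near $\e_*$, the function $w_{n-1}-P$ is analytic and has an isolated zero at $\e_*$. So its argument has a limit as $\e\downarrow\e_*$, while $\Theta_m\to\infty$. Therefore infinitely many isolated $2n$-returning values accumulate at $\e_*$.

We can thus choose inductively $2^{k-1}$ disjoint closed intervals in $(0,\e_1)$, each centred at an isolated $2^k$-returning value, with two intervals of step $k+1$ inside each interval of step $k$. We take the intervals of step $k$ so short that, on them, $w_0,\dots,w_{2^k-2}\in U\setminus\{P\}$ and $|w_{2^k-1}-P|<1/k$. The points that belong to an interval of every step form an uncountable set. For $\e$ in this set, all the $w_j$ are defined and different from $P$, and $\liminf|w_j-P|=0$. Since $B\le2/r^3$, Theorem~\ref{thm:passage}(3) gives $\liminf r(t)=0$. The orbit crosses the equator infinitely often, so it is oscillatory. This completes the proof of Theorem~\ref{thm:main}.

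\section{Extension of the orbits to the complex domain}\label{sec:outer}

\subsection{Spaces and a technical lemma}

For holomorphic $Z:\D_K\to\C^2$ we set $\|Z\|=\sup|Z|/\omega$ and $Z_\pm=Z_1\pm iZ_2$. The equation $Z'=\e^{-1}JZ+f$ is equivalent to $Z_\pm'=\mp i\e^{-1}Z_\pm+f_\pm$. With $e_\pm=e^{\mp i\pi/8}$, we define
\[
(\G f)_\pm(\chi)=\int_0^\infty e^{\mp ite_\pm/\e}\,f_\pm(\chi-te_\pm)\,e_\pm\,dt .
\]

\begin{lemma}\label{lem:G}
The operator $\G$ is a right inverse of $\partial_\chi-\e^{-1}J$, and $\|\G f\|\le C\e\|f\|$, with $C$ independent of $K$.
\end{lemma}

\begin{proof}
The rays $\chi-te_\pm$ stay in $\D_K$. For $\chi\in\D_K$, the vectors $\chi\pm i\sigma_0$ make an angle of at least $\pi/8$ with both $e_+$ and $e_-$. Hence $d\ge\sin(\pi/8)\,d(\chi)$ on the rays, and so $\omega\le C\omega(\chi)$ on them by \eqref{eq:orders}. The exponential has modulus $e^{-t\sin(\pi/8)/\e}$, which gives the bound. An integration by parts gives the first statement.
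\end{proof}

\subsection{The fixed point equation}

\begin{proposition}\label{prop:outer}
If $K$ is large and $\e$ is small, equation \eqref{eq:Z} has a solution $Z^u$ on $\D_K$ with $\|Z^u\|\le M\e$, where $M$ does not depend on $K$ or $\e$. It is real for real $\chi$, and $Z^u(0)$ is analytic in $\e$.
\end{proposition}

\begin{proof}
We solve
\[
Z=\G\left(\frac{\beta'}{2\beta}SZ+F(\cdot,Z)\right).
\]
By \eqref{eq:Fbounds} and Lemma~\ref{lem:G}, we can fix $M$ such that $\|\G F(\cdot,0)\|\le M\e/2$. On $\D_K$ we have $d\ge K\e/\sqrt2$. Hence, for small $\e$, both $\e\kappa$ and $\e|\beta'/\beta|$ are at most $C/K$. On the ball $\|Z\|\le M\e$ we have $|b||Z|^2\le M^2\e^2\kappa^2$, so Lemma~\ref{lem:F} applies. The Lipschitz constant of the right-hand side is at most
\[
C\left(K^{-1}+(1+M^2)K^{-2}\right),
\]
which is less than $1/2$ for large $K$. So there is a unique fixed point in the ball.

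The operator commutes with $Z\mapsto\overline{Z(\overline\chi)}$, and so the fixed point is real on the real axis. The same estimates hold, on a fixed domain, for complex $\e$ close to a given real value. This gives analyticity in $\e$.
\end{proof}

We fix a large $K$ and define $Z^s(\chi)=(Z_1^u(-\chi),-Z^u_2(-\chi))$ on $-\D_K$. This proves Theorem~\ref{thm:split}, except for formula \eqref{eq:split}.

\section{The inner equation}\label{sec:inner}

Put $\chi=i\sigma_0+\e T$, and let $\e\to0$ with $T,X,Y$ bounded and $T$ away from $0$. We have
\[
\rho_0\to(4/3)^{3/2}=\frac1{2\sigma_0},\qquad
\frac{\chi}{A^2}-i\sigma_0=\e\big(T-iX+o(1)\big).
\]
By the local form of $s$ and $b$ found in the proof of Lemma~\ref{lem:F},
\[
Q\to1,\qquad G\to(1-iX/T)^{1/4},\qquad \e\rho_0'/\rho_0\to0,\qquad \e b'/b\to1/(4T).
\]
These limits hold for the branches on $\D_0$ and on $-\D_0$ alike. Therefore \eqref{eq:XY} converges to the \emph{inner equation}
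\begin{equation}\label{eq:inner}
\frac{dX}{dT}=-W^{\rm in}_Y,\qquad \frac{dY}{dT}=W^{\rm in}_X+\frac{Y}{4T},\qquad
W^{\rm in}=\left(\frac{1-X^2}{(1-iX/T)^{1/2}}-Y^2\right)^{1/2}.
\end{equation}
It is single-valued for large $T$ and small $(X,Y)$. It is invariant under
\begin{equation}\label{eq:sym}
(T,X,Y)\mapsto(-T,-X,Y).
\end{equation}

\begin{lemma}\label{lem:unique}
Equation \eqref{eq:inner} has at most one solution that is $\OO(1/T)$ as $T\to-\infty$ along the real axis. The same is true for $T\to+\infty$.
\end{lemma}

\begin{proof}
The difference $D$ of two such solutions satisfies
\[
D'=\Big(J+\frac1{4T}\operatorname{diag}(0,1)+\OO(T^{-2})\Big)D .
\]
The matrix $J$ is skew-Hermitian. So, if $D\ne0$, then $|(\log|D|)'|\le1/(3|T|)$ for large real $T$. This gives $|D|\ge c|T|^{-1/3}$, which contradicts $D=\OO(1/T)$.
\end{proof}

Let $\V=\{T\in\C\mid\re T<|\im T|-K\}$.

\begin{proposition}\label{prop:match}
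As $\e\to0$, the functions $(b^{1/2}Z^{u})(i\sigma_0+\e T)$ and $(b^{1/2}Z^{s})(i\sigma_0+\e T)$ converge locally uniformly on $\V$ and on $-\V$, respectively. The limits $(X^u,Y^u)$ and $(X^s,Y^s)$ solve \eqref{eq:inner}, are $\OO(1/T)$, and satisfy
\begin{equation}\label{eq:us}
\big(X^s(T),Y^s(T)\big)=\big(-X^u(-T),Y^u(-T)\big).
\end{equation}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:outer}, both families are bounded by $M\e\kappa=M/|T|$ on compact subsets of their domains, once $\e$ is small. So they are normal families, and all their limits solve \eqref{eq:inner} and are $\OO(1/T)$. By Lemma~\ref{lem:unique} the limits are unique. The same lemma and the symmetry \eqref{eq:sym} give \eqref{eq:us}.
\end{proof}

\section{Difference between the solutions of the inner equation}

The set $\V\cap(-\V)$ has two components. We call $\V_-$ the lower one.

\begin{theorem}\label{thm:stokes}
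The solutions $(X^u,Y^u)$ and $(X^s,Y^s)$ do not coincide on $\V_-$.
\end{theorem}

\begin{proof}
Suppose that they do. By \eqref{eq:us} they also coincide on the upper component $-\V_-$. The union $\V\cup(-\V)$ has bounded complement. So the two solutions define one solution $(X,Y)$ that is holomorphic at $T=\infty$ and vanishes there.

We first reduce \eqref{eq:inner} to a scalar equation. In the variables $X$ and $\widehat Y=T^{-1/4}Y$ it is the Hamiltonian system
\[
X'=-\partial_{\widehat Y}\mathcal P,\qquad \widehat Y'=\partial_X\mathcal P,\qquad
\mathcal P=(n^2-\widehat Y^2)^{1/2},\qquad n^2=\frac{1-X^2}{(T-iX)^{1/2}} .
\]
Its Lagrangian is $n(1+X'^2)^{1/2}$. Set $q=(T-iX)^{1/2}$ and $v=T+iX$, so that $X=(v-q^2)/(2i)$. The graph of $X$ is then a geodesic of the complex metric
\[
n^2(dT^2+dX^2)=2(1-X^2)\,dq\,dv .
\]
By Maupertuis' principle, after a change of parameter it is a trajectory of the Lagrangian $\dot q\dot v-X^2$ with energy $\dot q\dot v+X^2=1$. The Euler--Lagrange equation for $v$ is $\ddot q=iX$. Hence $v=q^2+2\ddot q$, and the energy relation becomes
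\[
2q\dot q^2+2\dot q\dddot q-\ddot q^{\,2}=1 .
\]
Regard $y=\dot q^2$ as a function of $q$. Then $\ddot q=y_q/2$ and $\dot q\dddot q=y\,y_{qq}/2$, so
\begin{equation}\label{eq:y}
2qy+y\,y_{qq}-\tfrac14y_q^2=1 .
\end{equation}

On the other hand,
\[
y=(1-X^2)\frac{dq}{dv}=\frac1{2q}\,\frac{(1-X^2)(1-iX')}{1+iX'} .
\]
Since $X$ is holomorphic and vanishes at infinity, $q^{-2}=(T-iX)^{-1}$ is a holomorphic coordinate there. Thus $y=\sum_{k\ge0}y_k\,q^{-2k-1}$, with $y_0=1/2$, and this series \emph{converges} for large $q$.

Substituting the series into \eqref{eq:y} gives $y_1=0$ and
\[
y_{k+2}=-\frac12\sum_{j+l=k}\gamma_{jl}\,y_jy_l,
\]
where
\[
\gamma_{jl}=\frac{(2j+1)(2j+2)+(2l+1)(2l+2)}2-\frac{(2j+1)(2l+1)}4\ \ge\ \frac38(2j+1)^2 .
\]
By induction, $y_k=0$ for odd $k$, and $(-1)^ky_{2k}>0$. So all the non-zero terms of the sum have the same sign. Keeping only the term with $l=0$, we obtain
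\[
|y_{2k+2}|\ge\frac3{32}(4k+1)^2\,|y_{2k}| .
\]
The series therefore diverges, which is a contradiction.
\end{proof}

\section{Difference of the orbits. The exponentially small formula}\label{sec:diff}

We now prove \eqref{eq:split}. The difference $D=Z^u-Z^s$ is defined at $\chi=it$ for $0\le t\le\sigma_0-2K\e$, and there $d=\sigma_0-t$. By \eqref{eq:Z}, \eqref{eq:Fbounds} and Proposition~\ref{prop:outer},
\begin{equation}\label{eq:D}
\frac{dD_\pm}{dt}=\pm\frac1\e D_\pm-\frac{i\beta'}{2\beta}D_\mp+\OO\left(\frac{\e}{d^2}\right)|D| .
\end{equation}
Since $D(0)$ is real, $|D_+(0)|=|D_-(0)|=\Delta_\e$.

Suppose that $\Delta_\e\neq0$, and let $\eta=D_-/D_+$. As long as $|\eta|\le2$, equation \eqref{eq:D} gives $d\eta/dt=-2\eta/\e+\OO(1/d)$. Since $d$ decreases with $t$, it follows that
\[
|\eta|\le e^{-2t/\e}+C\e/d .
\]
As $K$ is large, $|\eta|\le2$ on the whole segment. Substituting this estimate into \eqref{eq:D}, we get
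\[
\frac{d}{dt}\log D_+=\frac1\e+\OO\left(\frac{e^{-2t/\e}}{d}+\frac{\e}{d^2}\right).
\]
Fix $\lambda\ge2K$ and integrate up to $\chi_\lambda=i(\sigma_0-\e\lambda)$. We obtain
\begin{equation}\label{eq:growth}
|D_+(\chi_\lambda)|=\Delta_\e\,e^{\sigma_0/\e-\lambda}\,e^{\OO(\e+1/\lambda)},\qquad |D_-(\chi_\lambda)|\le2|D_+(\chi_\lambda)| .
\end{equation}
If $\Delta_\e=0$, then $D\equiv0$, and \eqref{eq:growth} still holds.

We have $|b(\chi_\lambda)|^{1/2}=(c_2+o(1))(\e\lambda)^{1/8}$ for some $c_2>0$. By Proposition~\ref{prop:match},
\[
\e^{1/8}|D_+(\chi_\lambda)|\ \longrightarrow\ g(\lambda):=c_2^{-1}\lambda^{-1/8}\,\big|(X^u-X^s)+i(Y^u-Y^s)\big|_{T=-i\lambda}.
\]
If $g(\lambda)$ were zero, the inequality in \eqref{eq:growth} would show that the two inner solutions agree at $T=-i\lambda$. They would then agree on $\V_-$, contrary to Theorem~\ref{thm:stokes}. So $g(\lambda)>0$.

By \eqref{eq:growth}, the upper and lower limits of $\e^{1/8}e^{\sigma_0/\e}\Delta_\e$ as $\e\to0$ are both of the form $g(\lambda)\,e^\lambda e^{\OO(1/\lambda)}$. Hence they are finite and positive. Letting $\lambda\to\infty$ shows that they are equal. Their common value is $C_*$, and Theorem~\ref{thm:split} is proved.

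\appendix

\section{Proof of Theorem~\ref{thm:passage}}\label{app}

Here all orbits are real, $0<\delta\le\e^9$, and every $o(1)$ is uniform in $\delta$. We cut the orbit at
\[
\chi_1=\delta^{-3/4}.
\]

\subsection{Between the equator and $\chi_1$}

\begin{lemma}\label{lem:I}
Let $Z$ solve \eqref{eq:Z} and put $D=Z-Z^s$. Suppose that $|D|=(1+o(1))\delta$ at one end of $[0,\chi_1]$. Then $Z$ is defined on this interval, and
\[
\log D(\chi)-\log D(0)=-i\chi/\e+o(1).
\]
The corresponding time of flight is $(L+o(1))/\e$.
\end{lemma}

\begin{proof}
Let $\gamma=\beta'/(2\beta)$. The functions $\gamma$ and $\gamma'$ are bounded and integrable on $[0,\infty)$. As long as $|D|\le2\delta$, we have $b|Z|^2=\OO(\e^2+\delta^{7/8})$, so \eqref{eq:Fbounds} applies. In complex notation it gives
\[
(\log D)'=-\frac i\e-\gamma\,\frac{\overline D}{D}+\OO(E),\qquad E=\e\kappa^2+\frac{b\,\delta^2}{\e}.
\]
By \eqref{eq:orders},
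\[
\int_0^{\chi_1}E\,d\chi=\OO\big(\e+\e^{-1}\delta^2\chi_1^{5/2}\big)=\OO(\e+\e^{-1}\delta^{1/8})=o(1).
\]
Moreover,
\[
\frac{\overline D}D=\frac{\e}{2i}\left(\frac{\overline D}D\right)'+\OO\big(\e|\gamma|+\e E\big).
\]
Integrating by parts, the integral of $\gamma\overline D/D$ over any subinterval is $\OO(\e)$. Therefore $|D|=(1+o(1))\delta$, the condition $|D|\le2\delta$ persists, and the formula follows.

Finally, $dt=d\chi/(B^2p_\chi)=(1+o(1))\,d\chi/(\e b)$, and $\int_0^\infty d\chi/b=\int_0^1\beta\,ds=L$ by \eqref{eq:sigma}.
\end{proof}

At $\chi_1$ we have $Z^s=\OO(\e\delta^{9/8})=o(\delta)$ and $\beta=2+o(1)$. Hence, at that point,
\begin{equation}\label{eq:switch}
\widehat Z:=\frac a{\sqrt2}+i\sqrt2\,p=(1+o(1))\,\e D,\qquad \mu=(1+o(1))\mu_0,\qquad \mu_0:=\frac{\e^2\delta^2}2 .
\end{equation}

\subsection{Beyond $\chi_1$}

We use the time $\tau$ given by $d\tau=B\,dt$, and a dot now denotes $d/d\tau$. The motion is generated by
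\[
\frac{H-\e^2/2}B=\frac12Bp_\chi^2+\mu-\frac{\e^2}{2B}
\]
on its zero level. With $u=Bp_\chi$, which satisfies $|u|\le\e$, the equations are
\begin{equation}\label{eq:tau}
\dot\chi=u,\qquad \dot a=mp,\qquad \dot p=-\mu_a-\Phi,\qquad
\dot p_\chi=-\frac{B_\chi}{B^2}\,\frac{u^2+\e^2}2-\mu_\chi ,
\end{equation}
where $\Phi=B_aB^{-2}(u^2+\e^2)/2$.

For $\chi\ge\chi_1$ and $a=o(1)$, the expansion of $s$ at infinity gives
\begin{gather*}
B=(2+o(1))\chi^{3/2},\qquad \frac{B_\chi}B=\frac{3/2+o(1)}\chi,\qquad \frac{B_a}{B}=\OO(1),\\
\partial_a(B_aB^{-2})=\OO(\chi^{-3/2}),\qquad \partial_\chi(B_aB^{-2})=\OO(\chi^{-5/2}),\\
m=2+o(1),\qquad m_a=\OO(1),\qquad m_\chi=\OO(\chi^{-3/2}).
\end{gather*}
In particular $\mu_\chi=\OO(\mu\chi^{-3/2})$. Since $\mu\le\e^2/(2B)$, we obtain
\begin{equation}\label{eq:pchi}
\dot p_\chi=-\left(\frac34+o(1)\right)\frac{u^2+\e^2}{\chi B}<0 .
\end{equation}

Assume for the moment that $1/2\le\mu/\mu_0\le2$, so that $a,p=\OO(\e\delta)$. Put $\xi=\delta^2B$ and $\eta=p_\chi/(\e\delta^2)$. The energy relation is
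\begin{equation}\label{eq:xi}
\xi^2\eta^2+\xi\,\mu/\mu_0=1 .
\end{equation}
Hence $\xi\asymp(1+|\eta|)^{-1}$ and $\chi\asymp\delta^{-4/3}\xi^{2/3}$. It follows that $|\eta|\le C\delta^{-7/8}$ for $\chi\ge\chi_1$, and that $|\eta|\asymp\delta^{-7/8}$ at $\chi=\chi_1$. By \eqref{eq:pchi},
\begin{equation}\label{eq:dtau}
d\tau=(c_0+o(1))\,\e^{-1}\delta^{-4/3}\,\frac{\xi^{5/3}}{1+\xi^2\eta^2}\,|d\eta|,\qquad c_0=\frac43\,2^{-2/3}.
\end{equation}
Integrating in $\eta$, we find
\begin{equation}\label{eq:int}
\int\chi^{-\nu}\,d\tau\le C\e^{-1}\chi_1^{1-\nu},\qquad \nu=\tfrac32,\ \tfrac52 .
\end{equation}

We now estimate $\mu$. From \eqref{eq:tau} we get $\dot\mu=\mu_\chi u-\Phi\dot a$, that is,
\[
\frac d{d\tau}(\mu+\Phi a)=\mu_\chi u+\dot\Phi\,a .
\]
Since $\dot u=\OO(\e^2/\chi+\e^2\delta)$, we have
\[
\Phi=\OO(\e^2\chi^{-3/2}),\qquad \dot\Phi=\OO\big(\e^3\chi^{-5/2}+\e^3\delta\chi^{-3/2}\big).
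\]
Together with \eqref{eq:int}, these bounds give
\[
|\Phi a|+\int\big(|\mu_\chi u|+|\dot\Phi a|\big)\,d\tau\le C\mu_0\big(\e\delta^{1/8}+\delta^{3/8}\big)=o(\mu_0).
\]
Thus $\mu=(1+o(1))\mu_0$, and the assumption on $\mu$ persists while $\chi\ge\chi_1$.

By \eqref{eq:pchi} and \eqref{eq:dtau}, the orbit has exactly one mirror point, and it comes back to $\chi=\chi_1$ in finite time with $p_\chi<0$. At the mirror point, \eqref{eq:xi} gives $B=(1+o(1))\delta^{-2}$. More generally $\xi=(1+o(1))\,\xi_0(\eta)$, where $\xi_0$ is the positive root of $\xi^2\eta^2+\xi=1$. By \eqref{eq:dtau}, each of the two halves of this excursion lasts a $\tau$-time
\begin{equation}\label{eq:half}
\left(\frac{c_1}2+o(1)\right)\e^{-1}\delta^{-4/3},\qquad
c_1=c_0\int_{\R}\frac{\xi_0^{5/3}}{1+\xi_0^2\eta^2}\,d\eta\in(0,\infty).
\end{equation}
By \eqref{eq:int}, the physical time $\int d\tau/B$ of the excursion is $o(1/\e)$.

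Finally, $\mu_a=a/m+\OO(\mu)$ and $\Phi=o(\e\delta)$. So \eqref{eq:tau} gives
\begin{equation}\label{eq:angle}
\frac d{d\tau}\log\widehat Z=-i+o(1).
\end{equation}

\subsection{End of the proof}

We follow the orbit of $w$ up to $\chi_1$ by Lemma~\ref{lem:I}, and then through the excursion. When it is back at $\chi_1$, we have $|Z|=(1+o(1))\delta$. Time reversal replaces $Z$ by $\overline Z$ and makes $p_\chi$ positive. So Lemma~\ref{lem:I} applies to the last part of the orbit, with $D=\overline Z-Z^s$. It shows that the orbit reaches the equator with $|\Psi(w)-\overline P|=(1+o(1))\delta$. Adding the three times of flight gives (2).

Define $-\Theta$ as the total change of argument of three quantities: of $Z-Z^s$ on the first part, of $\widehat Z$ on the excursion, and of $Z-\overline{Z^s}$ on the last part. We include the two jumps at $\chi_1$, which are $o(1)$ by \eqref{eq:switch}. Define $-\Theta_m$ in the same way, stopping at the mirror point. Both functions are continuous in $(w,\e)$.

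The first and last parts contribute $\OO(\chi_1/\e)=o(\e^{-1}\delta^{-4/3})$. The contribution of the excursion is given by \eqref{eq:half} and \eqref{eq:angle}. This proves (1) and (3). \qed

\end{document}
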